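\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Db}{\mathrm{D^b}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bC}{\mathbf{C}}\newcommand{\bR}{\mathbf{R}}
\newcommand{\bQ}{\mathbf{Q}}\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bP}{\mathbf{P}}\newcommand{\bg}{\mathbf{g}}
\newcommand{\rH}{\mathrm{H}}\newcommand{\rK}{\mathrm{K}}
\newcommand{\tH}{\widetilde{\mathrm{H}}}\newcommand{\tO}{\widetilde{\mathrm{O}}}
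\newcommand{\tY}{{\widetilde{Y}}}\newcommand{\ttau}{\tilde\tau}
\newcommand{\hG}{\widehat\Gamma}\newcommand{\fs}{\mathfrak{s}}
\newcommand{\van}{\mathrm{van}}\newcommand{\hdg}{\mathrm{h}}
\DeclareMathOperator{\Ch}{Ch}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\covol}{covol}\DeclareMathOperator{\ad}{ad}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\begin{document}

\title[Birational Torelli for Gushel--Mukai and cubic fourfolds]
{A birational Torelli theorem for Gushel--Mukai and cubic fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every Gushel--Mukai fourfold outside a finite union of
Noether--Lefschetz divisors is irrational, is birational to no cubic fourfold,
and is birational to another Gushel--Mukai fourfold only if the two are period
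partners or duals. We prove the analogous result for cubic fourfolds. In
particular, the rational members of either family are not Zariski dense in moduli.

The proof rests on a birational invariant defined for all of these fourfolds: a
point of the K\"ahler moduli space of the K3 category, up to chains of rational
curves. This invariant also yields the conjecture of Kuznetsov and Perry that the
K3 category of a rational Gushel--Mukai fourfold is the derived category of a K3
surface.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper compares the birational geometry of Gushel--Mukai and cubic fourfolds
with their K3 categories.

\subsection{Background}
A \emph{Gushel--Mukai \textup{(}GM\textup{)} fourfold} is a smooth fourfold cut
out on the cone over $\mathrm{Gr}(2,5)\subset\bP^9$ by two hyperplanes and a
quadric. Kuznetsov and Perry \cite{KP1} attached to it a K3 category
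$\cA_X\subset\Db(X)$, analogous to that of a cubic fourfold. Their main results
\cite[Theorems 1.2 and 1.3]{KP1} concern two special families. An ordinary $X$
containing a quintic del Pezzo surface is rational, and $\cA_X$ is the derived
category of a K3 surface. A generic ordinary $X$ containing a plane
$\mathrm{Gr}(2,3)$ is birational to a cubic fourfold with an equivalent K3
category. They conjectured that the first conclusion extends to every rational GM
fourfold \cite[Conjecture 3.12]{KP1}, and later that GM fourfolds with equivalent
K3 categories are birational \cite[Conjecture 1.7]{KP2}.

The categorical side of these theorems has since been much extended. Period
partners and duals, which are birational by \cite{DK1}, have equivalent
categories \cite{KP2}. The category $\cA_X$ comes from a K3 surface along
infinitely many divisors in moduli \cite{PPZ}, and cubic fourfolds satisfy a
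derived Torelli theorem \cite{GZ}.

On the birational side, Katzarkov, Kontsevich, Pantev, and Yu \cite{KKPY} used
Iritani's blowup formula \cite{I5} to prove that a very general cubic fourfold is
irrational. Gu\'er\'e \cite{Gu} showed that a rational cubic has the Hodge
structure of a K3 surface. Benedetti, Manivel, and Perrin \cite{BMP} proved both
statements for GM fourfolds, the second with rational coefficients. The preprint
\cite{OA} proves irrationality of the very general cubic of each sufficiently
large admissible discriminant. It is noted in \cite{KM} that its arguments give
every rational cubic an associated K3 surface, and shown there that birational
cubics with nongeometric K3 categories are Fourier--Mukai partners. Each of these
irrationality criteria leaves a Zariski dense subset of moduli undecided.

\subsection{The K\"ahler moduli space}\label{ss:kahler}
By a \emph{Mukai lattice} we mean an even unimodular lattice $\Lambda$ of
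signature $(4,20)$ with a Hodge structure of K3 type, whose lattice $N$ of Hodge
classes is nondegenerate with two positive directions. We put $T=N^\perp$ and
\[
\cD=\{[\Omega]\in\bP(N_\bC)\mid(\Omega,\Omega)=0,\ (\Omega,\bar\Omega)>0\}.
\]
The isometries of $\Lambda$ that are trivial on $T$ form the group $\tO(N)$ of
isometries of $N$ that are trivial on $N^*/N$. The \emph{K\"ahler moduli space}
$\cK(\Lambda)$ is the Baily--Borel compactification of $\tO(N)\backslash\cD$. We
write $x\sim y$ if two of its points are equal or joined by a chain of rational
curves.

Let $X$ be a GM or cubic fourfold. The topological K-theory of $\cA_X$, with the
pairing $-\chi$, is a Mukai lattice $\tH(X)$. It has a primitive sublattice
$A_X\subset N$, isometric to $A_1^{\oplus2}$ or $A_2$ respectively, whose
orthogonal is the vanishing cohomology $\rH^4_\van(X,\bZ)$ up to sign and Tate
twist \cite{AT,Pe}. A reflection in $\tO(N)$ exchanges the two isotropic lines
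of $A_X\otimes\bC$. They therefore define one point $\bg_X\in\cK(\tH(X))$, the
\emph{Gepner point}. Compare \cite{FL} for cubics associated with generic K3
surfaces.

\subsection{Main results}
Our first result shows that the birational phenomena of \cite{KP1} are confined
to finitely many divisors.

\begin{theorem}\label{thm:main}
There is an integer $m_0$ with the following property. Let $X$ be a GM or cubic
fourfold such that $\rH^4_\van(X,\bZ)$ has no nonzero Hodge class of square at
most $m_0$. Then:
\begin{enumerate}
\item $X$ is irrational.
\item If $X$ is a GM fourfold, it is birational to no cubic fourfold, and a GM
fourfold is birational to $X$ if and only if it is a period partner or a dual
of $X$.
\item If $X$ is a cubic fourfold, it is birational to no GM fourfold, and a cubic
fourfold is birational to $X$ if and only if it is isomorphic to $X$.
\end{enumerate}
\end{theorem}

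The hypothesis removes finitely many Noether--Lefschetz divisors \cite{Ha,DIM}.
So the theorem holds at \emph{every} point of a dense Zariski open subset of
moduli, whatever the rank of the lattice of Hodge classes. By the theorems of
\cite{KP1}, some divisors must be removed. Our second result has no exceptions.

\begin{theorem}\label{thm:invariant}
Let $X$ be a GM or cubic fourfold, birational to a variety $X'$ which is a GM
fourfold, a cubic fourfold, or $\bP^4$. Then at least one of the following holds:
\begin{enumerate}
\item[(a)] $X'\neq\bP^4$, and there is a Hodge isometry $\tH(X)\cong\tH(X')$
under which $\bg_X\sim\bg_{X'}$.
\item[(b)] $\tH(X)$ is the Mukai lattice of a projective K3 surface, and
$\bg_X\sim y$ for a boundary point $y$ of $\cK(\tH(X))$.
\end{enumerate}
\end{theorem}

For a GM fourfold, $\cA_X$ is the derived category of a K3 surface exactly when
$N$ contains a hyperbolic plane \cite[Theorem 1.9]{PPZ}. Taking $X'=\bP^4$, we
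obtain \cite[Conjecture 3.12]{KP1}, which contains \cite[Theorem 1.2]{KP1}.

\begin{corollary}
If $X$ is a rational GM fourfold, then $\cA_X\simeq\Db(S)$ for a K3 surface $S$.
\end{corollary}

The converse fails, and so does \cite[Conjecture 1.7]{KP2}.

\begin{corollary}\label{cor:counter}
For every $k$ there are a K3 surface $S$ and $k$ irrational, pairwise
nonbirational GM fourfolds whose K3 categories are all equivalent to $\Db(S)$.
\end{corollary}

As in \cite{KKPY}, we follow a summand of quantum cohomology, an \emph{atom},
through a weak factorization. There are two main new steps. First, we prove that
a positivity property in the sense of $tt^*$ geometry is a birational invariant.
This gives the atom of $X$ a period in $\cD$ and leads to
Theorem~\ref{thm:invariant}. Second, we prove that under the hypothesis of
Theorem~\ref{thm:main} no rational curve passes through $\bg_X$
(Theorem~\ref{thm:curves}).

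\subsection{Further directions}
We have not computed a value for $m_0$, and we do not classify the fourfolds on
the exceptional divisors. It would be interesting to know whether alternative (a)
of Theorem~\ref{thm:invariant} always implies birationality.

\subsection{Organization of the paper}
In \S\ref{s:terp} we prove a continuity principle for $tt^*$ positivity. In
\S\ref{s:good} we define a class of good varieties, and in \S\ref{s:blowup} we
show that it is closed under blowing up and down. Theorem~\ref{thm:invariant} is
proved in \S\ref{s:invariant}. In \S\ref{s:curves} we prove
Theorem~\ref{thm:curves}, independently of the preceding sections, and deduce the
remaining results.

\subsection{Notation and conventions}
Varieties are smooth, connected, and projective over $\bC$. For a variety $Y$ of
dimension $n$, we write $\rH(Y)$ for its even cohomology and $\tau_{2k}$ for the
component of $\tau\in\rH(Y)$ of degree $2k$. The operator $\mu$ acts on
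$\rH^{2k}$ by $k-n/2$. We write $\rK(Y)$ for topological $\rK^0$ modulo torsion,
with its weight $0$ Hodge structure and its unimodular Euler form $\chi$. We put
$\Ch=\sum(2\pi i)^k\ch_k$, and $\hG_Y=\prod\Gamma(1+x_j)$ over the Chern roots
of $Y$. A complex class is \emph{Hodge} if it is a linear combination of rational
Hodge classes. The letters $c,C$ denote positive constants which may change from
line to line.

\section{TERP structures}\label{s:terp}

In this section we give a criterion for positivity to propagate in a family of
meromorphic connections.

\subsection{Positivity}
A \emph{TERP structure} $\cH$ (of weight $0$, see \cite{He,HS}) consists of:
\begin{itemize}
\item a holomorphic bundle on the $z$-line, with a connection whose only
singularity is a pole of order at most $2$ at $0$;
\item a flat symmetric pairing $\cH_{-z}\times\cH_z\to\bC$, holomorphic and
nondegenerate on $\bC$;
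\item a monodromy invariant real form $K$ of the space of multivalued flat
sections.
\end{itemize}
Writing $\fs(v)$ for the section given by $v\in K$, one requires that
$\chi(v,w)=(\fs(v)(e^{-\pi i}z),\fs(w)(z))$ be real. The \emph{exponents} are the
eigenvalues of $-z^2\nabla_z$ on the fiber at $0$. The \emph{twist}
$e^{-u/z}\cH$ has flat sections $e^{-u/z}\fs(v)$.

We call $\cH$ \emph{positive at $\rho>0$} if it has a holomorphic frame $e_i$ on
$|z|\le\rho$, real on $|z|=\rho$, with $(e_i(-z),e_j(z))=\delta_{ij}$. We call
this a \emph{positive frame}. Equivalently, the bundle on $\bP^1$ obtained by
attaching $\cH$ to its conjugate along the circle is trivial, and the Hermitian
form $(\bar a(-z),b(z))$ on its global sections is positive definite. This is the
condition ``pure and polarized'' of \cite{HS}. It is preserved by twists, sums,
summands, and tensor products.

We write $\cH_k\to\cH$ if on every disc, in suitable frames and real bases, the
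matrices of $\chi$ converge and those of $\fs$ converge locally uniformly away
from $0$. Triviality of a bundle on $\bP^1$ is open, so positivity is open in
$(\cH,\rho)$.

\begin{lemma}\label{lem:closed}
Suppose $\cH_k\to\cH$, each $\cH_k$ is positive on $(0,\rho_0]$, and $\cH$ is
positive at $\rho_0$. Then $\cH$ is positive on $(0,\rho_0]$.
\end{lemma}

\begin{proof}
By openness, there is $\rho_1>\rho_0$ such that $\cH_k$ is positive on
$(0,\rho_1]$ for large $k$. Define a metric $h_k$ on the flat bundle over
$0<|z|<\rho_1$ by declaring a positive frame for the radius $|z|$ to be
orthonormal at $z$. By the $tt^*$ equations this metric is harmonic, and its
Higgs field has eigenvalues $\pm u\,dz/z^2$ with $u$ an exponent
\cite{He,HS}. Simpson's estimate \cite[Lemma 2.7]{Si}, whose proof is local,
bounds the norm of the Higgs field on compact sets in terms of these eigenvalues.
So $d\log|\fs(v)|_{h_k}$ is locally bounded, uniformly in $k$ and $v$.

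The metrics $h_k$ converge on $|z|=\rho_0$. Hence they and their inverses are
bounded on each circle $|z|=\rho\le\rho_0$. The positive frames at $\rho$ and
their inverses are then bounded on this circle, hence on the disc, and by
reflection on a slightly larger disc. A subsequence converges to a positive frame
of $\cH$.
\end{proof}

\subsection{Gluing}
Fix a direction $\phi$ and a sector $\Sigma$ centered on it, of opening slightly
more than $\pi$. Let $\cH_1,\dots,\cH_m$ be TERP structures such that, for $i<j$,
the function $\Im(e^{-i\phi}u)$ is larger on every exponent of $\cH_i$ than on
every exponent of $\cH_j$. We call $\cH$ a \emph{gluing} of the $\cH_i$ if
$K=\bigoplus K_i$ with $\chi|_{K_i}=\chi_i$, and the resulting flat isomorphism
$\cH\cong\bigoplus\cH_i$ over $\Sigma$ is bounded with bounded inverse near $0$.

By Gronwall's inequality, the exponential rates of growth of nonzero flat
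sections of $\cH_i$ along a ray lie between the extreme rates of the functions
$e^{-u/z}$, for $u$ an exponent of $\cH_i$. Applying this to the rays
$\phi\pm\pi/2$ shows that the $K_i$ are determined by $\cH$ and that
$\chi(K_j,K_i)=0$ for $i<j$. A gluing of gluings is a gluing.

\begin{lemma}\label{lem:glue}
\textup{(1)} Each real block triangular form $\chi$ with diagonal blocks $\chi_i$
comes from a unique gluing, which depends continuously on $\chi$ and the $\cH_i$.

\textup{(2)} Suppose $\cH_i=e^{-u_i/z}\cR_i$, where $\cR_i$ is regular singular
and positive at all small $\rho$. Suppose that, in a flat basis, its positive
frames and their inverses are bounded by $C|z|^{-C}$ for $|z|\le\rho$ and bounded
$\arg z$. Then the gluing is positive at all small radii. This holds uniformly in
compact families in which the hypotheses hold uniformly.
\end{lemma}

\begin{proof}
Put $\chi_0=\bigoplus\chi_i$. By duality, an identification over $\Sigma$ gives
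one over $-\Sigma$. On the two overlaps they differ by the flat automorphisms
$\chi_0^{-1}\chi$ and $(\chi_0^t)^{-1}\chi^t$, which by triangularity are
$1+O(e^{-c/|z|})$. Conversely, reglue $\bigoplus\cH_i$ by these automorphisms.
After interpolating with a cutoff function of $\arg z$, the result is
$\bigoplus\cH_i$ with an operator $\bar\partial+a$, where $a=O(e^{-c/|z|})$
depends continuously on the data. Solving the $\bar\partial$-equation gives a
holomorphic frame across $0$, continuous in the data and bounded with bounded
inverse in the old frame. The pairing extends nondegenerately, and by Cauchy's
estimate the pole has order at most $2$. This proves (1).

For (2), which is a uniform case of \cite[Theorem 9.3]{HS}, put $\zeta=z/\rho$.
In positive frames of the $\cH_i$, the two automorphisms differ from $1$ by at
most
\[
C\rho^{-C}(|\zeta|+|\zeta|^{-1})^C
\exp\bigl(-c(|\zeta|+|\zeta|^{-1})/\rho\bigr).
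\]
So the bundle on $\bP^1$ is a perturbation of the trivial bundle which tends to
zero uniformly as $\rho\to0$. It has a global frame close to the given one, whose
Gram matrix is close to the identity.
\end{proof}

We need the converse as well. Mochizuki \cite{Mo} proved that a structure which
is positive at all small radii is a mixed TERP structure. Together with the
regular singular case of the opposite implication \cite[\S6]{HS}, this gives:

\begin{theorem}[\cite{Mo,HS}]\label{thm:mochizuki}
If a gluing of twists of regular singular structures $\cR_i$ is positive at all
small radii, then so is each $\cR_i$.
\end{theorem}

\subsection{Atoms}
For a variety $S$ of dimension $n$ and $v\in\rK(S)$, put
\[
\fs^0_S(v)=(2\pi)^{-n/2}z^{-\mu}z^{c_1(S)}\bigl(\hG_S\Ch(v)\bigr).
\]

\begin{definition}
An \emph{atom} is a TERP structure, with a lattice in $K$, of one of two kinds.
\begin{enumerate}
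\item Let $S$ be a variety of dimension at most $2$ with nef canonical class,
other than a K3 surface, and let $\tau\in\rH(S)$. Take $\rH(S)\otimes\cO$, the
Poincar\'e pairing, the lattice $\rK(S)$, and the flat sections
$e^{-\tau/z}\fs_S^0(v)$.
\item Let $\Lambda$ be a Mukai lattice, $\chi=-(\ ,\ )$, and
$\Omega,\Omega'\in\Lambda_\bC$ with $\Omega\neq0$ isotropic. Take any twist of
the submodule of the trivial connection $\Lambda\otimes\cO[z^{-1}]$ generated by
$z^{-1}\Omega+\Omega'$, $\Omega^\perp$, and $z\Lambda$. This is a \emph{K3 atom}
with \emph{period} $[\Omega]$.
\end{enumerate}
When the parameters are Hodge, the Hodge classes span a summand, the \emph{Hodge
part}. The atom is \emph{polarized} if this summand is positive at all small
radii.
\end{definition}

For a K3 surface, the formula in (1) gives a K3 atom with period
$\exp(\tau_2/2\pi i)$.

\begin{lemma}\label{lem:atoms}
A K3 atom is polarized if and only if $[\Omega]\in\cD$. For any atom, being
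polarized is an open condition on the Hodge parameters, and on this open set the
hypotheses of Lemma~\textup{\ref{lem:glue}(2)} hold locally uniformly.
\end{lemma}

\begin{proof}
We ignore twists and put $\zeta=z/\rho$. For a K3 atom let
$b=(\Omega,\bar\Omega)$ and $p=(\Omega,\Omega')$. If $b=0$, then $\Omega$ is a
global section of norm zero. Otherwise there are mutually orthogonal global
sections
\[
\{\Omega,\bar\Omega\}^\perp\subset N_\bC,\qquad
a=\zeta^{-1}\Omega+\rho pb^{-1}\bar\Omega,\qquad
\bar a=\zeta\bar\Omega+\rho\bar pb^{-1}\Omega .
\]
The first space is positive definite exactly when $b>0$, and $a,\bar a$ have norm
$b-\rho^2|p|^2/b$. So positivity at $\rho$ means $b>\rho|p|$.

For an atom of the first kind, a section $\alpha$ has flat coordinates
$z^{-c_1}z^\mu e^{\tau/z}\alpha$, and the real form is
$\hG_S\Ch(\rK(S)_\bR)$. Multiply the coordinates by $\zeta^{c_1}$, which is real
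on the circle. With $\gamma$ Euler's constant, put
\[
\Omega=e^{\tau_2-c_1\log\rho},\qquad \omega=-2\Re\tau_2,\qquad
\omega_\rho=\omega+2(\gamma-\log\rho)K_S .
\]
For a surface we obtain the preceding situation, with
$\int(\alpha_2\beta_2-\alpha_0\beta_4-\alpha_4\beta_0)$ in place of $\chi$, with
$\Omega'=\tau_4$, and with $2b=\omega_\rho^2$. For a curve,
$\zeta^{-1/2}\Omega$ and its conjugate are orthogonal global sections of norm
$\deg\omega_\rho$. A point is always positive. So the criteria are
\begin{equation}\label{eq:criteria}
\omega_\rho^2>2\rho\,\bigl|\textstyle\int\tau_4\bigr|\ \text{ for surfaces},
\qquad \deg\omega_\rho>0\ \text{ for curves}.
\end{equation}
By the Hodge index theorem, the atom is polarized exactly when
$K_S^\nu\,\omega^{n-\nu}>0$, where $\nu$ is the numerical dimension of $K_S$.
This is open. On this locus the frames above are bounded, locally uniformly, by
powers of $|\zeta|^{-1}$ and $|\log\rho|$, and so are their inverses.
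\end{proof}

\begin{proposition}\label{prop:continuity}
Let $\cH_t$, $t\in[0,1]$, be a family which is locally a gluing of Hodge parts of
atoms, with parameters and $\chi$ continuous in $t$. Suppose all $\cH_t$ are
positive at $\rho_0$. If one of them is positive on $(0,\rho_0]$, then all are.
\end{proposition}

\begin{proof}
The set of $t$ with this property is closed by Lemma~\ref{lem:closed}. At such a
$t$ the atoms are polarized, by Theorem~\ref{thm:mochizuki}.
Lemmas~\ref{lem:atoms} and \ref{lem:glue} give $\rho_1>0$ such that all nearby
structures are positive on $(0,\rho_1]$. Positivity on the compact interval
$[\rho_1,\rho_0]$ is open, so the set is open.
\end{proof}

\section{Good varieties}\label{s:good}

In this section we isolate the properties of quantum cohomology that will be
carried along a birational map.

\subsection{The quantum connection}
The quantum product on $\rH(Y)$ has the form
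$\star_\tau=\sum_de^{\tau_2\cdot d}c_d(\tau')$. Here $d$ runs over effective
numerical curve classes, $\tau'$ is the part of $\tau$ of degree at least $4$,
and $c_d$ is a polynomial. By the dimension axiom, a monomial of degree $k$
occurs in $c_d$ only if
\begin{equation}\label{eq:dimension}
k-C\le c_1(Y)\cdot d\le Ck+C.
\end{equation}
We call $Y$ \emph{convergent} if the coefficients of $c_d$ are
$O(C^{\omega\cdot d})$ for an ample class $\omega$. In this case let $M_Y$ be the
domain of normal convergence and $M_Y^\hdg$ its set of Hodge points. Both are
connected, because translation by $-t\omega$ preserves $M_Y$ for $t\ge0$ and
moves any compact set into it for $t\gg0$.

For $\tau\in M_Y$, the operator
$z\partial_z-z^{-1}\bigl(c_1+\sum(1-k)\tau_{2k}\bigr)\star_\tau+\mu$ and the
Poincar\'e pairing define a TERP structure $\cH_Y(\tau)$. Its real form is given
by $\fs(v)=L(\tau,z)\fs_Y^0(v)$ for $v\in\rK(Y)$, where $L$ is the standard
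fundamental solution in $\tau$, with classical part $e^{-\tau/z}$. The form
$\chi$ is the Euler form \cite{I2,GGI}. For Hodge $\tau$, the Hodge classes span
a summand $\cH_Y^\hdg(\tau)$.

We use two symmetries. Adding $2\pi i$ times the class of a line bundle to $\tau$
amounts to tensoring $\rK(Y)$ by its inverse. Replacing $z$ by $\rho z$ amounts
to replacing $\tau$ by
\begin{equation}\label{eq:scaling}
\tau^\rho=\textstyle\sum_k\rho^{k-1}\tau_{2k}-c_1(Y)\log\rho .
\end{equation}

A \emph{large radius sequence} is a sequence of Hodge classes whose components of
degree $2$ are $-t_k\omega+o(t_k)$, with $t_k\to\infty$ and $\omega$ real and
ample, and whose other components are bounded.

\begin{lemma}[cf.\ \cite{I3}]\label{lem:lrl}
Let $Y$ be convergent. Far enough along a large radius sequence, $\cH_Y^\hdg$ is
positive on any given compact set of radii.
\end{lemma}

\begin{proof}
Conjugate by $t_k^{-\mu}$. The quantum corrections are exponentially small, and
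multiplication by a bounded class of positive degree tends to zero. So, up to a
twist, the structures converge to the structure $\cH^\infty(Y,\omega)$ whose real
flat sections are $e^{\omega/z}z^{-\mu}i^{\deg/2}\alpha$, with $\alpha$ real and
Hodge. For a curve this limit is positive by \eqref{eq:criteria}. In general the
Lefschetz decomposition writes it as a sum of symmetric powers of that structure,
tensored with spaces of primitive Hodge classes. These spaces are positive
definite by the Hodge--Riemann relations.
\end{proof}

\subsection{Decomposition into atoms}
We call $\tau\in M_Y^\hdg$ \emph{regular} if, on a neighborhood of $\tau$ in
$M_Y$, the structure $\cH_Y$ is a gluing of atoms for a fixed decomposition
$\rK(Y)=\bigoplus\Lambda_i$ of integral Hodge structures. The parameters of the
atoms are required to be holomorphic, and Hodge at Hodge points. We call $Y$
\emph{atomic} if it is convergent and has a regular point.

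Let $U\subset M_Y$ be the locus where the number of distinct exponents is
maximal, and put $M_Y^\circ=U\cap M_Y^\hdg$. Regular points lie in $M_Y^\circ$. A
direction $\phi$ is \emph{admissible} if $\Im(e^{-i\phi}u)$ separates the
exponents.

\begin{lemma}\label{lem:continuation}
Let $Y$ be atomic. At every point of $M_Y^\circ$ and in every admissible
direction, $\cH_Y$ is a gluing of twists of regular singular structures. Their
lattices are Hodge isometric to the $\Lambda_i$, and along a path their
embeddings in $\rK(Y)$ change only by mutations. A piece which continues a K3
atom is either a K3 atom, with Hodge period varying holomorphically, or a twist
of $\Lambda_i\otimes\cO$. The nonregular points of the universal cover of
$M_Y^\circ$ lie in a proper analytic subset.
\end{lemma}

\begin{proof}
We use the classical theory of isomonodromic families \cite[Chapters II and
III]{Sa1}. Locally on $U$, the connection splits formally along $z=0$ into
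summands $e^{-u_i/z}\cR_i$, compatibly with the derivatives in $\tau$. By the
G\'erard--Levelt criterion, $\cR_i$ is regular singular exactly when
$z^{\operatorname{rk}\cR_i}(z\nabla_z)^k$ preserves it for all $k$. This
condition spreads from a neighborhood of a regular point to all of $U$ by the
identity theorem. So $\cR_i[z^{-1}]$ is locally independent of $\tau$.

For admissible $\phi$ the formal splitting lifts uniquely to $\Sigma$,
holomorphically and horizontally in $\tau$. We obtain a semiorthogonal
decomposition of $\rK(Y)_\bC$, locally constant in $(\tau,\phi)$. Across a
nonadmissible direction its summands change by mutations \cite{GGI,SaSh}. For a
semiorthogonal decomposition of a unimodular lattice into Hodge substructures,
mutations are Hodge isometries of the summands. This proves the first two
assertions.

Up to twist, the atoms of a given type form a locally closed subvariety of a
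Grassmannian of $\bC[[z]]$-lattices in $\cR_i[z^{-1}]$. For the first kind it is
an orbit of the unipotent group $\exp(\rH^{\ge2}(S)/z)$. For the second it is a
line bundle over a quadric, whose closure contains the single further point
$\Lambda_i\otimes\bC[[z]]$. By the identity theorem, $\cR_i$ stays in the
closure, has Hodge parameters at Hodge points, and lies in the open part away
from a proper analytic subset.
\end{proof}

\begin{definition}
A variety $Y$ is \emph{good} if it is atomic and, far enough along every large
radius sequence, $\cH_Y^\hdg$ is positive on $(0,1]$.
\end{definition}

\begin{lemma}\label{lem:one}
For an atomic variety, it suffices to check this condition on one large radius
sequence of regular points.
\end{lemma}

\begin{proof}
Join the $k$-th terms of this sequence and of any other by a segment. For large
$k$, Lemma~\ref{lem:lrl} gives positivity at $1$ on the whole segment, hence near
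it. By Lemma~\ref{lem:continuation} we can perturb the segment to a path of
regular points, keeping its initial point. Apply
Proposition~\ref{prop:continuity} along the path, and Lemma~\ref{lem:closed} to
reach the original endpoint.
\end{proof}

\begin{lemma}\label{lem:examples}
The following are good: varieties of dimension at most $2$ with nef canonical
class, projective spaces, and products $C\times\bP^1$ with $C$ a curve of
positive genus.
\end{lemma}

\begin{proof}
In the first case the quantum product is classical. So there is a single atom,
and \eqref{eq:criteria} applies.

Projective space is convergent \cite{I1}. At $\tau\in\rH^2$ its exponents are
simple, and the Stokes decomposition is given by a full exceptional collection
\cite{GGI}. So its atoms are points. At such $\tau$ the structure is positive at
every radius, by Sabbah's theorem on tame functions \cite[Theorem 4.10]{Sa2} and
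the identification of the real form with that of the mirror \cite{I2}.

Rational curves in $C\times\bP^1$ are vertical. Let $h$ be the class of a point
of $\bP^1$, and write $\tau=a+bh$ with $a,b\in\rH(C)$. The flat sections are
obtained by substituting $a,b$ in those of $\bP^1$ and multiplying by $\fs^0_C$.
The same substitution in the sectorial decomposition for $\bP^1$ exhibits a
gluing of the two atoms $\cH_C(a\pm2e^{b/2})$. For $\tau\in\rH^2$ the structure
is a tensor product, so Lemma~\ref{lem:one} applies.
\end{proof}

\section{Blowups}\label{s:blowup}

In this section we prove that goodness is a birational invariant of fourfolds.

\subsection{Statement of the result}
Let $\varphi\colon\tY\to Y$ be the blowup of a variety of dimension at most $4$
along a subvariety $\imath\colon Z\to Y$ of codimension $r\ge2$, with normal
bundle $\cN$. Let $\jmath\colon E\to\tY$ and $\pi\colon E\to Z$ be the maps from
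the exceptional divisor, and put $h=-[E]$. The index $m$ runs over $\{0\}$,
$\{-1,0\}$, or $\{-1,0,1\}$, for $r=2$, $3$, or $4$. Orlov's decomposition is
\begin{equation}\label{eq:orlov}
\rK(\tY)=\varphi^*\rK(Y)\oplus\bigoplus_m
\jmath_*\bigl(\pi^*\rK(Z)\otimes\cO(mh)\bigr).
\end{equation}

\begin{theorem}\label{thm:blowup}
Assume $Z$ is good. Then $\tY$ is good if and only if $Y$ is good. In that case
there are large radius sequences of regular points, one for $\tY$ and one for
each summand of \eqref{eq:orlov}, with the following property. After rescaling
$z$, the atoms along the first sequence are identified by \eqref{eq:orlov} with
the atoms along the others.
\end{theorem}

By Lemma~\ref{lem:examples} and the classification of surfaces, the theorem
implies that all varieties of dimension at most $2$ are good. Projective weak
factorization \cite{AKMW} then gives:

\begin{corollary}\label{cor:good}
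A fourfold birational to a good fourfold is good. Rational fourfolds are good,
and the lattices of their atoms have the form $\rK(S)$, with $\dim S\le2$ and
$K_S$ nef.
\end{corollary}

The proof starts from the formal decomposition of \cite{I5}. In
\S\ref{ss:conv} and \S\ref{ss:gamma} we lift it to a gluing, along the lines
proposed in \cite{I4}. Positivity is treated in \S\ref{ss:pos}.

\subsection{The formal decomposition}
Choose integral ample classes $\omega_a$ forming a basis of
$\mathrm{NS}(Y)_\bQ$. Put $\omega=\sum\omega_a$, $\ell=\sum\omega_a\log Q_a$, and
$\log\zeta_m=-\pi i(2m+1)/(r-1)$. We use Iritani's theorem
\cite[Theorem 5.18]{I5}, with the complements in \cite{I6}, in the following
form.

There is an invertible formal change of variables
$\ttau\mapsto(\tau,\varsigma_m)$, depending on $Q$ and $q$, which restricts to an
isomorphism on Hodge classes. There is also a formal isomorphism
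$\Psi=(\Psi_Y,\Psi_m)$ from the quantum connection of $\tY$ at
$\ttau+\varphi^*\ell+h\log q$ to the sum of those of $Y$ at $\tau+\ell$ and of
$Z$ at $\varsigma_m+\imath^*\ell-c_1(\cN)\log q/(r-1)$. It preserves the
pairings, and all these data are homogeneous, with $q$ of the same degree as
$z^{r-1}$. At $Q=\ttau=0$,
\begin{equation}\label{eq:leading}
\begin{gathered}
\tau=O(q^{-1}),\qquad
\varsigma_m=(r-1)\zeta_mq^{\frac1{r-1}}-c_1(\cN)\log\zeta_m
+O(q^{-\frac1{r-1}}),\\
\Psi_Y\varphi^*\alpha=\alpha+O(q^{-1}),\qquad
\Psi_m\jmath_*\pi^*\beta=a_m\,q^{\frac{1-r/2}{r-1}}
\bigl(\beta+O(q^{-\frac1{r-1}})\bigr),
\end{gathered}
\end{equation}
with constants $a_m\neq0$. Our $m=-1$ is Iritani's $j=r-2$; this shifts
$\varsigma$ by $2\pi ic_1(\cN)$, which does not change the connection.

By homogeneity we may set $q=1$. Then $\Psi$ is an invertible matrix over
$\bC[[x,z]]$. Here $x$ denotes either of the coordinate systems $(Q,\ttau)$ and
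$(Q,\tau,\varsigma_m)$, centered at the point $Q=\ttau=0$.

At $x=0$ the target is a sum of twists of regular singular connections, with
exponents $0$ and $(r-1)\zeta_m$. The direction $\phi=-\pi/4$ is admissible. So
$\Psi(0,z)$ is the asymptotic expansion of unique flat isomorphisms $\Psi_\pm(z)$
on $\pm\Sigma$, and $\Psi_+-\Psi_-=O(e^{-c/|z|})$ on the overlaps. By uniqueness
they commute with the residues $\omega_a$.

\subsection{Convergence}\label{ss:conv}
In the directions $x$, each of the two connections has a unique formal solution
$P(x,z)e^{-\ell/z}$ with $P(0,z)=1$. The Taylor coefficients of $P$ are
polynomials in $z^{-1}$, and $P(x,\infty)=1$. Write $P$ for the source and $P'$
for the target. By uniqueness, $\Psi(x,z)=P'\Psi(0,z)P^{-1}$.

\begin{lemma}\label{lem:transfer}
If either connection converges near $x=0$ in its own coordinates, then so do the
other connection and the change of variables. In that case $P'\Psi_+P^{-1}$ is
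bounded with bounded inverse on $\Sigma$, for small $x$ and $z$.
\end{lemma}

\begin{proof}
The argument is symmetric, so assume the source converges. We first show that for
each $\eta>0$ and all sufficiently small $x$,
\begin{equation}\label{eq:P}
\|P(x,z)^{\pm1}\|\le Ce^{\eta/|z|}.
\end{equation}
The homogeneous parts of $P$ in $x$ satisfy
$(kz+\ad\omega)P_k=-\sum_{j\ge1}C_jP_{k-j}$, where $\|C_j\|\le(C|x|)^j$. Since
$\ad\omega$ is nilpotent, there is $\nu$ such that
\[
\|P_k\|\le(C|x|)^k\prod_{j=1}^k\Bigl(1+\frac1{j|z|}\Bigr)^\nu
=(C|x|)^k\binom{k+1/|z|}{k}^{\nu}.
\]
The binomial coefficient is at most $\theta^{-k}(1-\theta)^{-1-1/|z|}$ for any
$0<\theta<1$. Taking $\theta$ small gives \eqref{eq:P} for $P$. The inverse
satisfies a recursion of the same shape.

Interpolate $\Psi_\pm$ by a cutoff function of $\arg z$ to get an invertible
matrix $\psi(z)$ on a small punctured disc. By \eqref{eq:P}, the matrix
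$a=P\psi^{-1}(\bar\partial\psi)P^{-1}$ is $O(e^{-c/|z|})$ for small $x$. On a
small disc, the Neumann series for the Cauchy transform solves
$\bar\partial g=ga$, with $g(x,z)$ close to $1$ and holomorphic in $x$. Then
$F=gP\psi^{-1}$ is holomorphic for $z\ne0$, and $F(0,z)$ extends invertibly over
$z=0$. Hence on a fixed small circle there is a Birkhoff factorization
$F=F_+F_-$, holomorphic in small $x$, with $F_-(x,\infty)=1$.

The Taylor coefficients in $x$ of $P\psi^{-1}P'^{-1}$ are asymptotic to those of
$\Psi^{-1}$, so they are bounded near $z=0$. Therefore those of $FP'^{-1}$ are
holomorphic on the disc. Uniqueness of the formal Birkhoff factorization gives
$P'=F_-$. So $P'$ converges, as does its connection matrix. That matrix applied
to the unit is the differential of the change of variables, which therefore
converges too. Finally, $P'\psi P^{-1}=F_+^{-1}g$, and
$P\psi^{-1}\Psi_+P^{-1}=1+O(e^{-c/|z|})$ by \eqref{eq:P}.
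\end{proof}

For $Y$, convergence near $x=0$ is equivalent to convergence in the sense of
\S\ref{s:good}, by Cauchy's estimates and \eqref{eq:dimension}. The same holds
for $\tY$. Indeed, $a\varphi^*\omega+c_1(\tY)$ is ample for $a\gg0$, and a class
$d$ is determined by $\varphi_*d$ and $c_1(\tY)\cdot d$. Thus $\tY$ is convergent
if and only if $Y$ is, and we assume this from now on.

\subsection{The integral structure}\label{ss:gamma}

\begin{proposition}\label{prop:gluing}
For small $x$ with all $Q_a\neq0$, the structure $\cH_\tY$ is a gluing of
$\cH_Y$ and $r-1$ copies of $\cH_Z$, at the corresponding parameters, with
respect to \eqref{eq:orlov}.
\end{proposition}

\begin{proof}
At $x=0$ the isomorphism $\Psi_+$ induces a linear isomorphism
$\Phi\colon\rK(\tY)_\bC\to\rK(Y)_\bC\oplus\bigoplus_m\rK(Z)_\bC$, which commutes
with the $\omega_a$. By Lemma~\ref{lem:transfer}, it suffices to show that $\Phi$
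is given by \eqref{eq:orlov}, up to a sign on each summand. We stay at $x=0$, but
let $q>0$ vary. By homogeneity $\Phi$ is independent of $q$. The computation that
follows is close to that of Shen and Shoemaker \cite{SS}.

Let $\delta_1,\dots,\delta_r$ be the Chern roots of $\cN$, and read an expression
$-hf(h,\delta)$ as $\jmath_*f$. Only curves contracted by $\varphi$ contribute.
The mirror theorem for $\cO(-1)\to\bP^{r-1}$, applied fiberwise (see \cite{SS}),
gives
\[
L^{-1}\varphi^*\alpha=\varphi^*\alpha\cdot J,\qquad
L^{-1}\jmath_*(h^l\pi^*\beta)=-\beta\,(zq\partial_q)^{l+1}J
\quad(0\le l\le r-2),
\]
\[
J(z)=q^{h/z}\sum_{k\ge0}q^k\,
\frac{\prod_{\nu=0}^{k-1}(-h-\nu z)}
{\prod_j\prod_{\nu=1}^k(\delta_j+h+\nu z)} .
\]
Put $y=qz^{1-r}$ and $G(u)=y^u\Gamma(u)\prod_j\Gamma(\delta_j-u)$. We have
$c_1(\tY)=c_1(Y)+(r-1)h$ and
$\hG_\tY=\hG_Y\hG_\cN^{-1}\Gamma(1-h)\prod_j\Gamma(1+\delta_j+h)$, so
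\[
z^{(r-1)h}\,\hG_\tY\cdot z^{\deg/2}J(-z)
=\hG_Y\hG_\cN^{-1}(-h)\prod_j(\delta_j+h)\sum_{k\ge0}G(k-h).
\]
Since $\pi_*f(h)=\Res_hf(h)/\prod_j(\delta_j+h)$, pushing forward turns this into
a sum of residues. With $w=\zeta_mq^{1/(r-1)}/z$, the sums that occur are
\begin{align*}
I&=-\sum_{k\ge0}\Res_{u=k}G(u)=\frac1{2\pi i}\int_{\Re u=-1/2}G(u)\,du,\\
I_m&=-\sum_{k\ge0}\Res_{u=k}G(u)e^{-2\pi imu}(1-e^{-2\pi iu})
=2\pi i\,G^{r,0}_{1,r}\Bigl(w^{r-1}\,\Big|\,
\begin{matrix}1\\ \delta_1,\dots,\delta_r\end{matrix}\Bigr),
\end{align*}
the last being Meijer's function. Write
$\langle\alpha,\gamma\rangle_Y
=(\alpha,(2\pi)^{-\dim Y/2}z^{-\mu}z^{c_1}\hG_Y\gamma)$, and similarly for $Z$.
Since $L(z)$ is adjoint to $L(-z)^{-1}$, we get
\begin{equation}\label{eq:pairings}
\begin{aligned}
(\varphi^*\alpha,\fs(\varphi^*v))
&=\bigl\langle\alpha,\Ch(v)(1+\imath_*(\hG_\cN^{-1}I))\bigr\rangle_Y,\\
\bigl(\jmath_*\pi^*\beta,\fs(\jmath_*(\pi^*v\otimes\cO(mh)))\bigr)
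&=(2\pi)^{-r/2}z^{1-r/2}
\bigl\langle\beta,\Ch(v)z^{c_1(\cN)}y\partial_yI_m\bigr\rangle_Z .
\end{aligned}
\end{equation}
The other components of these two sections are linear combinations of the
$(y\partial_y)^lI$ and of the $(y\partial_y)^lI_m$, respectively, with
coefficients of moderate growth.

The integral shows that $I=O(|y|^{-1/2})$ for $|\arg y|<(r+1)\pi/2$. Barnes's
asymptotic formula \cite[\S5.7]{Lu} gives
\[
I_m=\text{const}\cdot e^{-(r-1)w}\,w^{c_1(\cN)-r/2}\bigl(1+O(w^{-1})\bigr).
\]
It is valid for $|\arg w^{r-1}|<3\pi/2$ if $r=2$, and for
$|\arg w^{r-1}|<r\pi$ if $r>2$. For $r\le4$ and our values of $m$, all these
ranges contain $-3\pi/4\le\arg z\le\pi/4$, and hence contain $\Sigma$. So the
sections in each summand of \eqref{eq:orlov} have, on all of $\Sigma$, the growth
of the corresponding exponent. Therefore $\Phi$ is block diagonal.

Now fix $z$ and let $q\to\infty$. Since $\Psi$ preserves the pairings,
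\eqref{eq:leading} gives the leading terms of the left sides of
\eqref{eq:pairings}. They are $\langle\alpha,\Ch(\Phi v)\rangle_Y$ and a constant
multiple of
\[
(zw)^{1-r/2}e^{-(r-1)w}\bigl\langle\beta,\Ch(\Phi v)(zw)^{c_1(\cN)}\bigr\rangle_Z .
\]
The right sides have the same leading terms with $v$ in place of $\Phi v$. So
$\Phi$ is the identity on $\rK(Y)$ and a scalar on each copy of $\rK(Z)$.
Finally, $\Sigma$ contains two opposite rays, between which $\Psi_+$ preserves
the pairing up to $O(z^\infty)$. So $\Phi$ preserves $\chi$ on each summand, and
the scalars are $\pm1$.
\end{proof}

For fixed $Q$ the change of variables is a local isomorphism respecting Hodge
points, and regular points of an atomic variety are dense among Hodge points. If
$Y$ is atomic, we may therefore compose gluings to see that $\tY$ is atomic. If
$\tY$ is atomic, its decomposition refines \eqref{eq:orlov}, because both are
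determined by growth. So $Y$ is atomic. We now assume that both are.

\subsection{Positivity}\label{ss:pos}
Take $Q_a=e^{-t_k}$ with $t_k\to\infty$. Choose regular points
$\sigma_k=-t_k\varphi^*\omega+O(e^{-t_k})$ of $\tY$ whose images for $Y$ and $Z$
are regular. These images form large radius sequences. For $\epsilon\in[0,1]$,
let $\cH_{k,\epsilon}$ be the gluing of the Hodge parts in
Proposition~\ref{prop:gluing}, with the off-diagonal blocks of $\chi$ multiplied
by $\epsilon$. So $\cH_{k,1}=\cH^\hdg_\tY(\sigma_k)$, and $\cH_{k,0}$ is the
direct sum.

\step{1} \emph{There is $\rho_0\le1$ such that $\cH_{k,\epsilon}$ is positive at
$\rho_0$ for all $\epsilon$ and all large $k$.}

Rescale the summands as in Lemma~\ref{lem:lrl}. They converge to twists of
$\cH^\infty(Y,\omega)$ and $\cH^\infty(Z,\omega)$. By Riemann--Roch, an
off-diagonal entry $\chi(v,v')$ is an integral over $Z$ of $\ch(v^\vee)\ch(v')$
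times a fixed class. It vanishes if the degrees of the two Chern characters add
up to more than $2\dim Z$. So the rescaled entries involve only nonpositive
powers of $t_k$, and they converge. By Lemma~\ref{lem:glue}(2) the limiting
gluings are all positive at some small $\rho_0$. Lemma~\ref{lem:glue}(1) and
openness finish the step.

\step{2} \emph{There is $\delta>0$ such that $\cH_{k,1}$ is positive on
$[\rho_0,e^{\delta t_k}]$ for large $k$.}

If not, positivity fails along a subsequence at radii $\rho_k\ge\rho_0$ with
$\log\rho_k=o(t_k)$. Rescale the radius to $1$ by \eqref{eq:scaling}, and drop
the index $k$. Up to an exponentially small error, the parameter becomes
$-t\varphi^*(\omega+o(1))+h\log q$ with $q=\rho^{1-r}$, and only contracted
curves contribute. We may assume that $q$ converges. Put $s=|\log q|$ if
$q\to0$, and $s=1$ otherwise, so that $s/t\to0$.

Write $\mu=\mu_1+\mu_2$, where $\mu_2$ is $0$ on $\varphi^*\rH(Y)$ and is
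$l-(r-2)/2$ on $\jmath_*(h^l\pi^*\rH(Z))$ for $0\le l\le r-2$. Thus $\mu_1$ is
the grading of $Y$ or of $Z$. We have
\[
h\cdot\varphi^*\alpha=-\jmath_*\pi^*\imath^*\alpha,\qquad
\jmath_*(h^{r-1}\pi^*\beta)=\varphi^*\imath_*\beta
-\sum_{j\ge1}\jmath_*\bigl(h^{r-1-j}\pi^*(c_j(\cN)\beta)\bigr),
\]
where $j\le r-1$. So cup product never lowers $\mu_1$. Identify the exceptional
part with $\rH(Z)\otimes\rH(\bP^{r-2})$ by sending $i\,\jmath_*(h^l\pi^*\beta)$
to $\beta\otimes h_0^l$, where $h_0$ is the hyperplane class.

Conjugate by $t^{-\mu_1}s^{-\mu_2}$. An operator of bidegree $(a,b)$ is
multiplied by $(s/t)^as^{-a-b}$. The pairing converges to the sum of the
Poincar\'e pairings of $Y$ and $Z\times\bP^{r-2}$. Multiplication by
$t\varphi^*\omega$ becomes $\omega$, and multiplication by $sh$ tends to $h_0$.
The only quantum correction to $h\star$ sends $h_0^{r-2}$ to $-q$.

If $q$ has a nonzero limit, the structures therefore converge to
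\[
\cH^\infty(Y,\omega)\ \oplus\
\cH^\infty(Z,\omega)\otimes\cH_{\bP^{r-2}}(h_0\log(-q)),
\]
with a twist of the second summand if $r=2$. The real forms do agree. Indeed, on
the second summand $\hG_\tY$ tends to
$\hG_{\bP^{r-2}}\cdot\pi h_0/\sin\pi h_0$, and both $\pi h_0/\sin\pi h_0$ and
$e^{\pi ih_0}$ preserve $\bigoplus_l\bR(ih_0)^l$. If $q\to0$, the correction
disappears, since $qs^C\to0$. The last factor is then replaced by
$\cH^\infty(\bP^{r-2},h_0)$. Both limits are positive, by the proofs of
Lemmas~\ref{lem:lrl} and~\ref{lem:examples}. This contradicts openness.

\step{3} We may take $\delta$ so small that the points $\sigma_k^{\rho}$, with
$\rho=e^{\delta t_k}$, form a large radius sequence in the ample direction
$\varphi^*\omega+\delta c_1(\tY)$. By Step 2 and Lemma~\ref{lem:one}, $\tY$ is
good exactly when $\cH_{k,1}$ is positive on $(0,\rho_0]$ for large $k$. By
Lemmas~\ref{lem:lrl} and~\ref{lem:one}, $Y$ is good exactly when the same holds
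for $\cH_{k,0}$.

In an admissible direction near $-\pi/4$, the $\cH_{k,\epsilon}$ are gluings of
Hodge parts of atoms which do not depend on $\epsilon$. So Step 1 and
Proposition~\ref{prop:continuity} show that the two conditions are equivalent.
The sequences just constructed have the property required in
Theorem~\ref{thm:blowup}, whose proof is now complete. \qed

\section{The birational invariant}\label{s:invariant}

In this section we identify the K3 atom of a GM or cubic fourfold and follow its
period through a weak factorization.

\subsection{GM and cubic fourfolds}

\begin{proposition}\label{prop:X}
A GM or cubic fourfold $X$ is good. Its atoms are points and one K3 atom, with
lattice $\tH(X)$. Far along a large radius sequence in $\rH^2(X)$, the period of
this atom is $\bg_X$.
\end{proposition}

\begin{proof}
Each family is connected and has a rational member $X_0$; for GM fourfolds see
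\cite[Lemma 4.7 and Proposition A.2]{KP1}. By Corollary~\ref{cor:good}, $X_0$ is
good. Parallel transport identifies $\cH_X$ and $\rK(X)$ with $\cH_{X_0}$ and
$\rK(X_0)$, apart from the Hodge structures. The Zariski closure of the monodromy
contains $G=\mathrm{SO}(\rH^4_\van)$ \cite[\S4.4]{De}, so $\cH_X$ is
$G$-equivariant. At $\tau\in\rH^2$, the exponent $0$ has multiplicity $24$, the
other exponents are simple, and $c_1\star$ kills $\rH^4_\van$ \cite{Be,BMP}.

Near a regular point of $X_0$ the decomposition into atoms is constant, hence
$G$-invariant. So one of its lattices $\Lambda\cong\rK(S)$ contains the lattice
$V$ of classes with Chern character in $\rH_\van^4$. The lattice $V$ is
nondegenerate of rank $22$, and $\Lambda$ has rank at most $24$ by
semicontinuity of multiplicities. The Serre operator of $\Lambda$ is unipotent
and trivial on $V$, so it differs from $1$ by an operator of rank at most $1$.
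This forces $K_S$ to be numerically trivial, and then $S$ is a K3 surface.
Consequently $\Lambda$ has rank $24$, the other atoms are points, and the points
of $\rH^2$ lie in $M^\circ_{X_0}$.

Let $\tau\in\rH^2$ be far along a large radius sequence, and apply
Lemma~\ref{lem:continuation} to $X_0$ at $\tau$. The piece of rank $24$ is not
$\Lambda\otimes\cO$, by Theorem~\ref{thm:mochizuki}, because $\chi$ is not
positive definite on its Hodge classes. So it is a K3 atom. Its period is
$G$-invariant, hence orthogonal to $V$.

The Hodge group of $X$ is a connected subgroup of $G$. So all summands are Hodge
substructures for $X$. At nearby Hodge points of $X$ this group preserves the
period line, and acts trivially on it by continuity. Thus $\tau$ is regular for
$X$. The structure $\cH_X^\hdg(\tau)$ is the sum of its $G$-invariant part, which
is also a summand for $X_0$, and a trivial connection on the positive definite
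space of vanishing Hodge classes. By Lemma~\ref{lem:one}, $X$ is good.

Finally, $V$ is primitive in both even unimodular lattices $\Lambda$ and
$\tH(X)$, and in the latter it equals $A_X^\perp$. Its orthogonal in $\Lambda$ is
even and positive definite of rank $2$, with discriminant $4$ or $3$. So it is
isometric to $A_X$. Every isometry of the discriminant form of $A_X$ lifts to
$A_X$, so the identity of $V$ extends to a Hodge isometry $\Lambda\cong\tH(X)$.
\end{proof}

\subsection{Limits of periods}
Let $Y$ be a good variety which is either a surface or a fourfold with
$h^{2,0}=0$. Fix a K3 atom of $Y$, with lattice $\Lambda$.

The transcendental part of $\rK(Y)$ lies in the middle degree. It is orthogonal
to the Hodge classes, $\chi$ is symmetric on it, and tensoring by line bundles
fixes it. By semiorthogonality, $T\subset\Lambda$ is then orthogonal on both
sides to the other atoms, so mutations fix it pointwise. Hence the embedding
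$T\to\rK(Y)$ is independent of all choices. It singles out the atom over all of
$M_Y^\circ$, and the monodromy of the atom lies in $\tO(N)$.

By Theorem~\ref{thm:mochizuki} and Lemmas~\ref{lem:atoms}
and~\ref{lem:continuation}, wherever $\cH_Y^\hdg$ is positive on $(0,1]$ this
piece is a K3 atom with period in $\cD$. Let $L(Y,\Lambda)\subset\cK(\Lambda)$ be
the set of limit points of the periods along large radius sequences in
$M_Y^\circ$.

\begin{lemma}\label{lem:limits}
Any two points $x,y\in L(Y,\Lambda)$ satisfy $x\sim y$.
\end{lemma}

\begin{proof}
The period is unchanged by \eqref{eq:scaling} and does not depend on $\tau_0$. So
we need only consider sequences with $\tau_0=0$ and $\tau'\to0$.

Choose a basis of $\mathrm{NS}(Y)_\bQ$ consisting of integral ample classes
$\omega_a$, and write $\tau_2=\sum\omega_a\log Q_a$. Let $B$ be a small polydisc
in the coordinates $(Q,\tau')$, with $\tau'$ Hodge. Since $Y$ is good, the period
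is a locally liftable holomorphic map to $\tO(N)\backslash\cD$ on the complement
of a hypersurface in $B$. After shrinking $B$, blowups with smooth centers turn
this hypersurface into a normal crossing divisor. By Borel's theorem \cite{Bo},
the period then extends to a holomorphic map from the blown up polydisc to
$\cK(\Lambda)$.

The fiber over $0\in B$ is connected by chains of rational curves, by induction
on the number of blowups. This proves the claim for sequences whose direction
lies in the open cone spanned by the $\omega_a$. These cones cover the ample
cone, which is connected.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:invariant}}
Connect $X$ to $X'$ by a projective weak factorization. All fourfolds in it have
$h^{2,0}=0$, and they are good by Proposition~\ref{prop:X} and
Corollary~\ref{cor:good}. Start with the K3 atom of $X$. For it,
$\Lambda=\tH(X)$ and $\bg_X\in L(X,\Lambda)$.

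By Theorem~\ref{thm:blowup}, this atom persists under a blowup. Under a blowdown
it passes either to the next fourfold or to the center. In every case the two
sets of limits meet, because the periods agree along the sequences in that
theorem. By Lemma~\ref{lem:limits}, all limits that we encounter are equivalent
to $\bg_X$.

If the atom reaches $X'$, then $X'\neq\bP^4$, and Proposition~\ref{prop:X} gives
(a). Otherwise it becomes an atom of a center, which must be a surface with
$p_g>0$. Contracting $(-1)$-curves removes only point atoms, so it is the unique
atom of the minimal model $S$. Hence $S$ is a K3 surface with Mukai lattice
$\Lambda$. Its period $\exp(\tau_2/2\pi i)$ tends to a cusp along a large radius
sequence, which gives (b). \qed

\section{Rational curves through the Gepner point}\label{s:curves}

In this section we prove a uniform statement about orthogonal modular varieties,
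and use it to finish the proof of Theorem~\ref{thm:main}.

\subsection{Statement of the result}

\begin{theorem}\label{thm:curves}
There is an integer $m_0$ with the following property. Let $N$ be a lattice of
signature $(2,n-2)$ with $n\le24$. Let $A\subset N$ be a primitive positive
definite sublattice of rank $2$ and discriminant at most $4$. Suppose that
$|(v,v)|>m_0$ for all nonzero $v\in A^\perp$. Then no rational curve in the
Baily--Borel compactification of $\tO(N)\backslash\cD$ passes through a point
given by an isotropic line of $A_\bC$.
\end{theorem}

As in \cite{BT}, the plan is to show that a curve meets the orbifold locus and
the boundary in few points compared with its area. We do this by applying Poisson
summation to Kudla's Green functions \cite{Ku}.

Suppose there is such a curve. Unless stated otherwise, constants in this section
are absolute. We shall choose a large number $R$, and then $m_0$ large in terms
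of $R$. Put $D=|\disc N|$.

\subsection{Setup}
For $g\in\tO(N)$ of finite order, let $N_g$ be the orthogonal of the invariant
lattice. The restriction $N^*\to N_g^*$ is surjective and $(1-g)N^*\subset N$.
Hence $(1-g)N_g^*\subset N_g$, and
\begin{equation}\label{eq:Ng}
|\disc N_g|\le|\det(1-g|_{N_g})|\le2^n .
\end{equation}
If $g$ fixes $[\Omega]\in\cD$, then either $g\Omega=\Omega$ and
$\Omega\perp N_g$, or $\Omega\in N_g\otimes\bC$.

Take an irreducible component of the preimage of the curve in $\cD$ that passes
through the given line. No $g\ne1$ fixes it pointwise. Otherwise
$N_g\subset A^\perp$ or $A\subsetneq N_g$. In both cases $N_g\cap A^\perp$ would
be a nonzero definite lattice of bounded discriminant, and so would contain a
short vector.

The curve therefore carries a nonconstant variation of Hodge structure on
$\bP^1\setminus S$, for a finite set $S$, with fiber $N$ and monodromy in
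$\tO(N)$. Since $\cD$ is a union of bounded domains, the variation extends over
points with trivial local monodromy. We remove these from $S$. For a local
holomorphic lift $\Omega$ put $\lambda=-dd^c\log(\Omega,\bar\Omega)$, where
$dd^c=\frac i{2\pi}\partial\bar\partial$. The Ahlfors--Schwarz lemma gives
$|S|\ge3$ and
\begin{equation}\label{eq:schwarz}
\int\lambda\le C|S| .
\end{equation}
Let $N_0\subset N$ consist of the vectors identically orthogonal to $\Omega$. It
is a monodromy invariant sublattice of $A^\perp$, of strictly smaller rank.

\subsection{A Green function}
For $v\in N_\bR$ put $\phi_v=2|(v,\Omega)|^2/(\Omega,\bar\Omega)$. The Hodge norm
is $|v|^2=2\phi_v-(v,v)$, and in this norm $N$ has covolume $D^{1/2}$. Define
\[
\xi(v)=e^{\pi(v,v)}\int_{2\pi\phi_v}^\infty e^{-x}\frac{dx}x,\qquad
\Xi=\sum_{v\in N\setminus N_0}\xi(v/R)
+\frac{R^n}{D^{1/2}}\sum_{w\in N^*\setminus N_{0,\bQ}}\xi(Rw).
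\]
Then $\Xi$ is a function on $\bP^1\setminus S$ with values in $[0,\infty]$. The
omitted vectors give a constant
\[
\kappa=\sum_{v\in N_0}e^{-\pi|v|^2/R^2}
+\frac{R^n}{D^{1/2}}\sum_{w\in N^*\cap N_{0,\bQ}}e^{-\pi R^2|w|^2}.
\]

\begin{lemma}\label{lem:green}
The series $\Xi$ converges in $L^1_{\mathrm{loc}}$, and
$dd^c\Xi\le\kappa\lambda$ on $\bP^1\setminus S$.
\end{lemma}

\begin{proof}
In this paragraph constants may depend on the curve. Let $W\subset N_\bR$ be the
span of the real and imaginary parts of all values of $\Omega$, and let $v_W$ be
the projection of $v$ to $W$. The monodromy acts isometrically on the definite
space $W^\perp$. By the theorem of the fixed part \cite{Sch}, any
$v\in N^*\setminus N_{0,\bQ}$ has an infinite orbit. So words of length at most
$k$ in fixed generators produce at least $k$ distinct vectors, of norm at most
$|v|+C^k|v_W|$ at a base point. Counting lattice points gives
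$-\log|v_W|\le C(1+|v|)^n$. The linear map sending $v\in W$ to the holomorphic
function $(v,\Omega)$ is injective. Hence the integral of
$\log^+(1/\phi_v)$ over a small disc is also at most $C(1+|v|)^n$. Since
$\xi(v)\le e^{-\pi|v|^2}\log(1+1/2\pi\phi_v)$, the series converges.

At a point where $\lambda\ne0$, let $\eta$ be a unit vector spanning the
projection of the derivative of $\Omega$ to $\{\Omega,\bar\Omega\}^\perp$. Then
\[
dd^c\log\phi_v=\lambda+[\operatorname{div}(v,\Omega)],\qquad
\tfrac i{2\pi}\,\partial\phi_v\wedge\bar\partial\phi_v
=2\phi_v|(v,\eta)|^2\lambda .
\]
It follows that
\[
dd^c\xi(v)=f(v)\lambda-e^{\pi(v,v)}[\operatorname{div}(v,\Omega)],\qquad
f(v)=\bigl(4\pi|(v,\eta)|^2-1\bigr)e^{-\pi|v|^2}.
\]
The quadratic form $|(v,\eta)|^2$ has trace $1$, so the Fourier transform of $f$
is $-f$. Poisson summation gives
\[
\sum_{v\in N}f(v/R)+\frac{R^n}{D^{1/2}}\sum_{w\in N^*}f(Rw)=0 .
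\]
The vectors in $N_{0,\bQ}$ contribute $-\kappa$ to the left side, so the others
contribute $\kappa$.
\end{proof}

\begin{lemma}\label{lem:kappa}
If $m_0$ is large in terms of $R$, then $\kappa\le2$.
\end{lemma}

\begin{proof}
Since $N_0\subset A^\perp$, the first sum in $\kappa$ tends to $1$ uniformly as
$m_0\to\infty$, by a packing argument.

Let $M$ be the projection of $N$ to $A^\perp_\bR$. Its dual is
$N^*\cap A_\bR^\perp$, its covolume is $(D/\disc A)^{1/2}$, and its points are at
distance at least $\sqrt{m_0}/4$ from each other. Choose a unit vector
$x\in A_\bR^\perp$ orthogonal to $N_0$, and consider
\[
\Theta(t)=\sum_{v\in M}e^{-\pi|v+tx|^2/R^2}
=\frac{R^{n-2}}{\covol M}\sum_{w\in M^*}e^{-\pi R^2|w|^2}e^{2\pi it(w,x)} .
\]
The mean of $\Theta$ over $t\in\bR$ is the sum of the terms with $w\perp x$. So
it is at least $R^{-2}$ times the second term of $\kappa$.

On the other hand, as $m_0\to\infty$, the function $\Theta$ is uniformly bounded.
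It tends to $0$ uniformly on the set where $tx$ is at distance more than
$m_0^{1/4}$ from $M$. The remaining $t$ have density $O(m_0^{-1/4})$. So the mean
tends to $0$.
\end{proof}

\subsection{Contribution of a puncture}

\begin{lemma}\label{lem:puncture}
Suppose $R$ is large, and $m_0$ is large in terms of $R$. Let $t$ be a local
coordinate at a point of $S$. Then $\Xi\ge cR\log|t|^{-2}$ near $t=0$.
\end{lemma}

\begin{proof}
The local monodromy $g\ne1$ is quasi-unipotent \cite{Sch}, so $u=g^e$ is
unipotent for an absolute constant $e$. Put $t=s^e$.

Suppose first that $u=1$. Then the period extends to $s=0$, with value a fixed
point $[\Omega_0]\in\cD$ of $g$. For $v\perp\Omega_0$ we have
$\phi_v=O(|s|^2)$, so
\[
\xi(v)\ge e^{\pi(v,v)}\log|s|^{-2}-O(1).
\]
It suffices to show that the resulting coefficients of $\log|s|^{-2}$ in $\Xi$
add up to at least $cR$.

If $N_g\perp\Omega_0$, then $N_g$ is definite. By \eqref{eq:Ng} it contains a
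nonzero vector $v$ of bounded square. This vector is not in $N_0$, and its
multiples contribute $\sum_{k\ne0}e^{\pi k^2(v,v)/R^2}\ge cR$.

Otherwise $\Omega_0\in N_g\otimes\bC$, and $N_g$ has rank $j\ge2$. The lattice
$N^*\cap N_g^\perp$ is orthogonal to $\Omega_0$ and has covolume
$(|\disc N_g|/D)^{1/2}$. By Poisson summation and \eqref{eq:Ng},
\[
\frac{R^n}{D^{1/2}}\sum_{w\in N^*\cap N_g^\perp}e^{\pi R^2(w,w)}
\ge\frac{R^j}{|\disc N_g|^{1/2}}\ge2^{-n/2}R^2 .
\]
The vectors in $N_{0,\bQ}$ account for at most $\kappa\le2$ of this sum, so the
others contribute at least $cR$.

Now suppose $u\ne1$, and put $y=\log|s|^{-2}$. By the Schwarz lemma, $u$ moves
the period by a distance at most $C/y$. So it changes Hodge norms by a factor at
most $1+C/y$. Since $u$ is unipotent and triangular in some orthonormal basis, it
follows that $\|u-1\|\le C/y$ for large $y$.

Let $B=(u-1)^k$ be the last nonzero power, and let $I\subset N$ be the saturation
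of its image, of rank $j$. The operator $B$ is $(-1)^k$-symmetric and $B^2=0$. So
$I$ is isotropic, and $kj\ge2$ because a skew form has even rank. As
$BN^*\subset N$, we may regard $B$ as an integral nondegenerate tensor in
$I\otimes I$. Taking determinants gives
\[
\covol(I)^2\le\|B\|^j\le(C/y)^2 .
\]
By Minkowski's theorem, $I$ has at least $cRy$ nonzero vectors with $|v|\le R$.
They are isotropic, so none lies in $N_0$, and each satisfies
$\xi(v/R)\ge\int_\pi^\infty e^{-x}dx/x$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:curves}}]
By \eqref{eq:schwarz}, $\lambda$ extends to a finite measure on $\bP^1$. Let
$\psi$ be a subharmonic potential for it near a point of $S$. By
Lemma~\ref{lem:green}, $\kappa\psi-\Xi$ is subharmonic on the punctured disc. It
is bounded above, so it extends subharmonically. By Lemma~\ref{lem:puncture}, its
$dd^c$ has mass at least $cR$ at the puncture. Thus $\kappa\lambda-dd^c\Xi$ is a
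positive measure on $\bP^1$, of total mass $\kappa\int\lambda$. With
Lemma~\ref{lem:kappa} and \eqref{eq:schwarz} we get
\[
cR\,|S|\le\kappa\int\lambda\le2C|S| .
\]
This is false when $R>2C/c$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
By Theorem~\ref{thm:curves}, $\bg_X$ is equivalent to no other point of
$\cK(\tH(X))$. So alternative (b) of Theorem~\ref{thm:invariant} cannot occur,
and $X$ is irrational.

If $X$ is birational to a GM or cubic fourfold $X'$, then (a) provides a Hodge
isometry taking $\bg_X$ to $\bg_{X'}$. After composing with an element of
$\tO(N)$, it takes $A_X$ to $A_{X'}$. So $X$ and $X'$ are of the same kind, and
their vanishing lattices are Hodge isometric.

Cubic fourfolds with this property are isomorphic \cite{Vo}. For a GM fourfold,
the vanishing Hodge lattice determines the associated Lagrangian subspace up to
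isomorphism and duality \cite{DK2,OG1,OG2}. So $X'$ is a period partner or a dual
of $X$. Conversely, period partners and duals are birational \cite[\S4]{DK1}.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:counter}}]
Let $n>2m_0$ be a product of $k$ distinct primes congruent to $1$ modulo $4$. By
\cite[\S6 and Theorem 8.1]{DIM}, the period map of GM fourfolds covers a dense
open subset of each divisor of discriminant $2n$. Moreover, a very general
fourfold $X$ on such a divisor has the transcendental lattice of a K3 surface $S$
with Picard lattice $\langle2n\rangle$. By \cite[\S1.14]{Ni}, $\tH(X)$ is the
Mukai lattice of $S$, the lattice $N$ is the sum of $\langle2n\rangle$ and a
hyperbolic plane, and $\mathrm O(N)\to\mathrm O(N^*/N)=\{\pm1\}^k$ is surjective.

For $g\in\mathrm O(N)$, the orthogonal of $gA_X$ in $\tH(X)$ is isometric to the
vanishing lattice \cite{Ni}. It defines a very general point of a divisor of
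discriminant $2n$. So it comes from a GM fourfold $X_g$ with
$(\tH(X_g),A_{X_g})\cong(\tH(X),gA_X)$. By \cite[Theorem 1.9]{PPZ} and the
derived Torelli theorem for K3 surfaces \cite{Or}, we have
$\cA_{X_g}\simeq\Db(S)$. The generator of $N\cap(gA_X)^\perp$ has square at least
$n/2$ in absolute value, so Theorem~\ref{thm:main} applies to $X_g$.

If $X_g$ and $X_{g'}$ are birational, the preceding proof gives a Hodge isometry
$f$ of $\tH(X)$ with $f(gA_X)=g'A_X$. It acts by $\pm1$ on $T$, which has odd
rank, and hence on $N^*/N$. The isometry $g'^{-1}fg$ of $N$ preserves $A_X$. So
it acts by $\pm1$ on the rank one lattice $N\cap A_X^\perp$, and hence on
$N^*/N\cong\bZ/2n$. Thus $g$ and $g'$ have the same image in
$\{\pm1\}^k/\pm1$. We obtain at least $2^{k-1}\ge k$ birational classes.
\end{proof}

\end{document}
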